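\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\ZZ}{\mathbb{Z}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\coker}{coker}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Graded algebras of global dimension three]
{Noetherian connected graded algebras of global dimension three are Artin--Schelter regular}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that a connected graded algebra of global dimension three is
Artin--Schelter regular if it is noetherian on one side, or if it is a
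finitely generated domain of subexponential growth. The base field and the
degrees of the generators and relations are arbitrary. This removes the
quadratic hypothesis from a theorem of Stephenson and Zhang. As an
application, a finitely generated connected graded domain of global dimension
three either has exponential growth or is noetherian of GK-dimension three.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

A commutative noetherian connected graded algebra of finite global dimension
is a polynomial ring, and is therefore Gorenstein. In their definition of a
non-commutative regular algebra, Artin and Schelter \cite{AS} imposed the
Gorenstein condition as a separate axiom. It makes the resolution of the
trivial module self-dual, and the classification of regular algebras of
dimension three \cite{AS}, \cite{ATV1}, \cite{St1}, \cite{St2} starts from that
self-duality.

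It is natural to ask whether the axiom is redundant for noetherian algebras.
Stephenson and Zhang showed that it is in global dimension two \cite{SZ1}, and
for quadratic algebras of global dimension three \cite{SZ2}. Rogalski and
Sierra then constructed noetherian Koszul domains of global dimension four
that are not Gorenstein \cite{RS}. Polynomial extensions of these give
counterexamples in all higher dimensions. As far as we know, the general case
in dimension three has remained open.

We settle that case: \emph{every right noetherian connected graded algebra of
global dimension three is Artin--Schelter regular} (Theorem \ref{thm.main}).
The existing classification therefore covers all such algebras. The chain
condition is needed only to show that the algebra is a finitely generated
domain of subexponential growth, and these properties alone imply regularity
(Theorem \ref{thm.domain}). In particular, they imply that the algebra is
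noetherian.

\section{Terminology and notation}

\subsection{Graded algebras and modules}

We work over an arbitrary field $k$. Throughout, $A=k\oplus A_1\oplus
A_2\oplus\cdots$ is a {\sf connected graded} $k$-algebra that is finitely
generated, not necessarily in degree one. Finite generation is automatic if
$A$ is noetherian on one side, because homogeneous generators of the one-sided
ideal $A_{\ge 1}$ generate $A$ as an algebra.

Modules and ideals are graded. Apart from localizations, all modules are
bounded below and have finite dimensional components. We write $M(j)$ for the
module with $M(j)_i=M_{i+j}$, and $k$ for $A/A_{\ge1}$. The {\sf Hilbert
series} of $M$ is $H_M(t)=\sum_i(\dim M_i)t^i$, and we set $h(r)=\dim A_r$.

\subsection{Resolutions and duals}

Every module $M$ has a minimal free resolution, and $\pd M$ is the largest $i$
such that $\Tor_i^A(M,k)\neq0$. The left and right global dimensions of $A$
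both equal $\pd k$. We reserve the notation $P_\bullet\to k$ for the minimal
resolution of the right module $k$.

If $F$ is free, $F^{\le r}$ denotes the free summand generated by the elements
of degree $\le r$. It has finite rank. A differential $F'\to F$ in a minimal
resolution sends $(F')^{\le r+1}$ into $F^{\le r}$.

If $M$ has a resolution by finitely generated free modules, we write
$$
M^*=\Hom_A(M,A),\qquad D^iM=\Ext^i_A(M,A).
$$
These are graded modules on the opposite side. For the right module $k$ we put
$E^i=D^ik$.

\subsection{Growth}
\label{sect.growth}

The algebra $A$ has {\sf subexponential growth} if $\limsup h(r)^{1/r}\le1$,
that is, if $H_A(t)$ converges for $|t|<1$. Otherwise it has {\sf exponential
growth}. We use the theorem of Stephenson and Zhang \cite{SZ1} that a right
noetherian, locally finite, graded algebra has subexponential growth.

\subsection{Regular algebras}
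\label{sect.regular}

We call $A$ {\sf Artin--Schelter regular} of dimension $d$ if it has global
dimension $d$, has polynomial growth, and satisfies the {\sf Gorenstein
condition}
$$
\Ext^i_A(k,A)=0\ \text{ for } i\ne d,\qquad \dim\Ext_A^d(k,A)=1.
$$
This condition is left-right symmetric, since it says that the dual of
$P_\bullet$ is, up to shifts, the minimal resolution of the left module $k$.

By the work of Artin, Schelter, Tate, Van den Bergh and Stephenson \cite{AS},
\cite{ATV1}, \cite{ATV2}, \cite{St1}, \cite{St2}, an Artin--Schelter regular
algebra of dimension three is a left and right noetherian domain with the
Hilbert series of a weighted polynomial ring in three variables (see
\cite[Theorem 2.8.1]{DV} for this summary). Regularity is preserved by
extension of the base field and these conclusions descend, so they hold over
any $k$. We need them only for the converse implications in Theorem
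\ref{thm.main} and for what follows it.

\subsection{The vanishing of $E^2$}

Let $A$ be a domain of subexponential growth and global dimension three. It is
not hard to see that $E^0=E^1=0$, and the Gorenstein condition then reduces to
the vanishing of $E^2$. We measure $E^2$ by a number $e(E^2)$, which for a
polynomial ring would be the multiplicity in codimension one.

In section \ref{sect.duals} we show that $e(E^2)\ge1$ if $E^2\ne0$, and that
$$
e(D^2L)\ \ge\ e(E^2)\cdot\dim L_j
$$
for every finite dimensional module $L$ and every $j$. So if $E^2\neq 0$, then
$e(D^2(A/J))\ge h(r-1)$ for every right ideal $J\subset A_{\ge r}$ of finite
codimension.

In section \ref{sect.ideals} we bound $e(D^2(A/J))$ from above in terms of a
presentation of $J$. We then construct right ideals $J$ with so few generators
that the two bounds are incompatible. They come from filling almost all of
$A_{r+m}$ with independent translates $xA_m$, where $r\gg m\gg0$.

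The lemma that provides these translates is a standard argument about locally
linearly dependent operators \cite{Am}, \cite{BS}. Bachner \cite{Ba} has used
that theory to tile approximate representations of amenable domains. The
estimate we extract is analogous to the use of F{\o}lner sets to bound
homology torsion in amenable groups \cite{KKN}.

\subsection{The noetherian case}

In section \ref{sect.noeth} we show that a right noetherian algebra of global
dimension three is a domain, so that the preceding argument applies to it. For
two-sided noetherian algebras this is the graded form of Snider's theorem on
local rings \cite{Sn}. The one-sided version is proved by computing classes in
the Grothendieck group $\ZZ[t,t^{-1}]$ of finitely generated graded modules.

\section{Hilbert series}
\label{sect.hilb}

In this section $A$ has subexponential growth.

If $F$ is a finitely generated free module, then $H_F(t)/H_A(t)$ tends to the
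rank of $F$ as $t\to1^-$. Consequently, a free module of finite rank cannot be
embedded in one of smaller rank.

\begin{definition}
For a graded vector space $V$ that is bounded below and has finite dimensional
components, set
$$
e(V)=\liminf_{t\to1^-}\frac{H_V(t)}{(1-t)H_A(t)}\ \in[0,\infty].
$$
\end{definition}

If $V$ is a subquotient of $W$, then $e(V)\le e(W)$. If $W$ is a direct sum of
$b\geq 1$ shifts of $V$, then $e(W)=b\,e(V)$.

\begin{lemma}
\label{lem.pd1}
If $M$ is a non-zero left or right module with $\pd M\le1$, then $e(M)\ge1$.
\end{lemma}

\begin{proof}
We do not assume that $M$ is finitely generated. Let $0\to G_1\to G_0\to M\to0$
be a minimal resolution, and let $g_i(r)$ be the rank of $G_i^{\le r}$. Since
$G_1^{\le r}$ embeds in $G_0^{\le r-1}$, we have $g_1(r)\le g_0(r-1)\le
g_0(r)$. Thus the last factor in the identity
$$
\frac{H_M(t)}{1-t}=H_A(t)\sum_r\bigl(g_0(r)-g_1(r)\bigr)t^r
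$$
has non-negative coefficients. If $a$ is the lowest degree in which $M$ is
non-zero, then $g_0(a)\ge1$ and $g_1(a)=0$. Hence $H_M(t)\ge t^a(1-t)H_A(t)$
for $0<t<1$.
\end{proof}

Suppose that $A$ is a domain. Since a free module of rank two does not embed
in $A$, the non-zero homogeneous elements satisfy both Ore conditions.
Inverting them gives a graded division ring $Q$. The {\sf rank} of a right
module $M$ is the rank of the free $Q$-module $M\otimes_AQ$. It is additive on
exact sequences.

\begin{lemma}
\label{lem.finite}
If $A$ is a domain of global dimension three, then each $P_i$ is finitely
generated.
\end{lemma}

\begin{proof}
We have $P_0=A$, and $P_1$ has finite rank, say $b$, because $A$ is finitely
generated. Let $b_i(r)$ be the rank of $P_i^{\le r}$. The kernel of $P_1\to
P_0$ has rank $b-1$ and is the union of the images of the $P_2^{\le r}$. So
there is an $r_0\geq 0$ such that, for $r\ge r_0$, we have $b_1(r)=b$ and the
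image of $P_2^{\le r}$ has rank $b-1$. Since $P_3^{\le r+1}$ embeds in the
kernel of $P_2^{\le r}\to P_1$, it follows that $b_3(r+1)\le b_2(r)-b+1$ for
$r\ge r_0$. Writing $\sigma_r=1-b_1(r)+b_2(r)-b_3(r)$ for $r\ge0$, we obtain
\begin{equation}
\label{eq.sigma}
\sigma_r\ \ge\ b_3(r+1)-b_3(r)\ \ge\ 0\qquad\text{for } r\ge r_0.
\end{equation}

Put $u(t)=\sum_{r<r_0}\sigma_rt^r$ and $v(t)=\sum_{r\ge r_0}\sigma_rt^r$. The
exactness of $P_\bullet\to k$ gives the identity of formal series
$$
H_A(t)v(t)=(1-t)^{-1}-H_A(t)u(t).
$$
The right-hand side converges for $0<t<1$, and both factors on the left have
non-negative coefficients. Therefore
$$
v(t)=\frac1{(1-t)H_A(t)}-u(t)\qquad\text{for }0<t<1.
$$
The powers of a non-zero element of degree $a>0$ show that
$(1-t)H_A(t)\ge(1-t)/(1-t^a)\ge1/a$. Thus $v$ is bounded on $(0,1)$. Its
coefficients are non-negative integers, so $\sigma_r=0$ for $r\gg0$. By
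\eqref{eq.sigma}, $b_3(r)$ is eventually constant, and then so is $b_2(r)$.
\end{proof}

The next lemma is well known (cf.\ \cite[Section 2]{ATV2} and \cite{SZ1}).

\begin{lemma}
\label{lem.series}
Suppose that $A\ne k$ and that $P_\bullet$ is a finite complex of finitely
generated modules. Then $p(t)=H_A(t)^{-1}$ is a polynomial. Let $\ell$ be its
degree and $n$ its order of vanishing at $t=1$.
\begin{enumerate}
\item We have $n\ge1$ and $p(t^{-1})=\pm t^{-\ell}p(t)$.
\item If $A$ is a domain and $A_j\ne0$ for all $j\gg0$, then $h(r)/r^{n-1}$
tends to a finite positive limit as $r\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
The resolution shows that $p=\sum(-1)^iH_{P_i}/H_A$. This belongs to $\ZZ[t]$
and has constant term $1$.

(1) Because $H_A$ converges in the open unit disc, every root of $p$ has
absolute value $\ge1$. The product of these absolute values is the reciprocal
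of a positive integer. So all roots lie on the unit circle and the leading
coefficient is $\pm1$. By Kronecker's theorem the roots are roots of unity.
Counted with multiplicity they are stable under complex conjugation, hence
under inversion, which gives the functional equation. If $|\zeta|=1$ and
$0<t<1$, then $|H_A(\zeta t)|\le H_A(t)$, so every root has multiplicity at
most $n$. If $n=0$, then $p=1$ and $A=k$.

(2) The partial fraction expansion of $1/p$ gives a periodic function
$\alpha(r)$, with non-zero mean, such that $h(r)/r^{n-1}-\alpha(r)\to0$.
Whenever $A_j\ne0$ we have $h(r+j)\ge h(r)$ for all $r$, and hence
$\alpha(r+j)\ge\alpha(r)$ for all $r$. This holds for all large $j$, so
$\alpha$ is a constant, which must be positive.
\end{proof}

\section{Duals of finite dimensional modules}
\label{sect.duals}

In this section and the next, $A$ is a domain of subexponential growth and
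global dimension three. We use $p$, $\ell$ and $n$ as in Lemma
\ref{lem.series}. By Lemma \ref{lem.finite}, every finite dimensional right
module has a resolution by finitely generated free modules.

\begin{lemma}
\label{lem.depth}
If $L$ is a finite dimensional right module, then $D^0L=D^1L=0$. Furthermore,
$n\ge2$.
\end{lemma}

\begin{proof}
By induction on $\dim L$ we may take $L=k$. Since $A$ is a domain other than
$k$, we have $E^0=0$.

Suppose that $0\to A\to X\to k(j)\to0$ is a non-split extension of right
modules. The kernel of $X\to X\otimes_AQ$ meets $A$ trivially. If it were
non-zero it would split the extension, so $X$ embeds in $X\otimes_AQ=Q$. Now
$X$ is generated by $1$ and one further homogeneous element $a^{-1}b$, with
$a,b\in A$. Left multiplication by $a$ identifies a shift of $X$ with a right
ideal, so $\pd X\le2$. But $\Tor^A_3(X,k)\cong\Tor^A_3(k(j),k)\ne0$. This
contradiction shows that $E^1=0$.

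Let $x$ be a non-zero element of degree $a>0$. If $n=1$, then
$H_{A/xA}(t)=(1-t^a)/p(t)$ is bounded as $t\to1^-$, so $A/xA$ is finite
dimensional. This is impossible because $D^1(A/xA)\cong(A/Ax)(a)\ne0$.
\end{proof}

\begin{lemma}
\label{lem.euler}
If $L$ is a finite dimensional right module, then
\begin{equation}
\label{eq.euler}
H_{D^2L}(t)-H_{D^3L}(t)=\pm t^{-\ell}H_L(t^{-1}),
\end{equation}
with a sign that is independent of $L$. Hence $e(D^2L)=e(D^3L)$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem.depth}, the left-hand side of \eqref{eq.euler} is
$\sum_i(-1)^iH_{D^iL}$, which is additive in $L$. It therefore suffices to
treat $L=k$. In that case it equals
$$
\sum_i(-1)^iH_{P_i^*}(t)=p(t^{-1})H_A(t)=\pm t^{-\ell}
$$
by Lemma \ref{lem.series}. The right-hand side of \eqref{eq.euler} is bounded
as $t\to1^-$, whereas $(1-t)H_A(t)\to\infty$ because $n\ge2$. This gives the
last assertion.
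\end{proof}

On finite dimensional modules, $D^2$ turns surjections into injections and
$D^3$ turns injections into surjections. Since $e$ does not distinguish the two
functors, we can pass to arbitrary subquotients.

\begin{proposition}
\label{prop.lower}
If $L$ is a finite dimensional right module and $L_j\neq 0$, then
$$
e(D^2L)\ \ge\ e(E^2)\cdot\dim L_j .
$$
\end{proposition}

\begin{proof}
Put $L'=L_{\ge j}$ and $S=L_{\ge j}/L_{>j}$, so that $S$ is a sum of $\dim L_j$
copies of $k(-j)$. The map $D^3L\to D^3L'$ is surjective because $D^4=0$. The
map $D^2S\to D^2L'$ is injective because $D^1(L_{>j})=0$. Two applications of
Lemma \ref{lem.euler} give
$$
e(D^2L)=e(D^3L)\ge e(D^3L')=e(D^2L')\ge e(D^2S)=e(E^2)\cdot\dim L_j,
$$
as claimed.
\end{proof}

{\bf Warning.}
We are not assuming that $A$ is noetherian or coherent, so we do not know at
this stage that $E^2$ is finitely generated. That is why the next proof passes
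to a finite subcomplex before dualizing.

\begin{proposition}
\label{prop.pd}
The left module $E^2$ has projective dimension at most one. In particular, if
$E^2\ne0$, then $e(E^2)\ge1$.
\end{proposition}

\begin{proof}
Let $Y=\coker(P_1^*\to P_2^*)$. Since $E^0=E^1=0$,
$$
0\to P_0^*\to P_1^*\to P_2^*\to Y\to0
$$
is a minimal resolution. The module $E^2$ is the kernel of $Y\to P_3^*$. Thus
$Y/E^2$ embeds in a free module, and $\pd(Y/E^2)\le2$. The long exact sequence
for $\Tor$ shows that $\Tor_3^A(k,E^2)=0$ and that
$$
\Tor^A_2(k,E^2)\longrightarrow\Tor^A_2(k,Y)=k\otimes_AP_0^*=k
$$
is injective. We must show that it is not an isomorphism.

Suppose that it is. Let $0\to G_2\to G_1\to G_0\to E^2\to0$ be a minimal
resolution, and lift the inclusion $E^2\subset Y$ to a map of complexes
$\varphi_i:G_i\to P_{2-i}^*$. Then $k\otimes\varphi_2$ is an isomorphism, and
hence so is $\varphi_2$. The composition of $\varphi_0$ with $P_2^*\to P_3^*$
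is zero.

Since $G_2$ has rank one, there are finitely generated free summands
$G_1'\subset G_1$ and $G_0'\subset G_0$ such that $G_2\to G_1'\to G_0'$ is a
subcomplex. Its dual is a complex $C_\bullet$ of free right modules with
$$
C_0=G_2^*,\qquad C_1=(G_1')^*,\qquad C_2=(G_0')^*,\qquad C_3=0.
$$
The duals of the $\varphi_i$, together with the zero map $P_3\to C_3$, form a
map of complexes $\psi:P_\bullet\to C_\bullet$ in which $\psi_0$ is an
isomorphism.

By the minimality of $G_\bullet$, the image of $C_1\to C_0$ lies in
$C_0A_{\ge1}$. It is therefore killed by the composition of $\psi_0^{-1}$ with
$P_0\to k$. Since $P_\bullet$ is a resolution, this map $C_0\to k$ lifts to a
map of complexes $\theta:C_\bullet\to P_\bullet$. Now $\theta\psi$ lifts the
identity of $k$, so it induces the identity on $\Tor_3^A(k,k)\ne0$. But
$\theta\psi$ is zero on $P_3$. This contradiction proves that $\pd E^2\le1$.

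The last assertion follows from Lemma \ref{lem.pd1}.
\end{proof}

\section{Right ideals of finite codimension}
\label{sect.ideals}

The hypotheses of section \ref{sect.duals} remain in force. We begin with the
upper bound that will be played against Proposition \ref{prop.lower}.

\begin{lemma}
\label{lem.upper}
Let $J$ be a right ideal of finite codimension, and let
$$
0\to K\to F=\bigoplus_{i=1}^gA(-a_i)\to J\to0
$$
be exact. If $K$ is generated in degrees $\le b$, then
$$
e\bigl(D^2(A/J)\bigr)\ \le\ (g-1)b-\sum_{i=1}^ga_i .
$$
\end{lemma}

\begin{proof}
The module $K$ has rank $g-1$, and it is finitely generated by Schanuel's
lemma. Among its homogeneous generators choose $g-1$ that form a basis of
$K\otimes_AQ$, and let $b_1,\dots,b_{g-1}\le b$ be their degrees. They generate
a free submodule $F'$ such that $K/F'$ has rank zero. Hence $(K/F')^*=0$, and
$K^*$ embeds in $(F')^*$.

By Lemma \ref{lem.depth}, restriction is an isomorphism $A^*\to J^*$. Since
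$\Ext_A^1(J,A)\cong D^2(A/J)$, there is an exact sequence
$$
0\to A\to F^*\to K^*\to D^2(A/J)\to0.
$$
It follows that $H_{D^2(A/J)}(t)\le f(t)H_A(t)$ for $0<t<1$, where
$$
f(t)=1-\sum_{i=1}^gt^{-a_i}+\sum_{j=1}^{g-1}t^{-b_j}.
$$
We have $f(1)=0$, so $f(t)/(1-t)$ tends to $-f'(1)=\sum b_j-\sum a_i$ as
$t\to1$.
\end{proof}

The following lemma is proved by the maximal rank argument familiar from the
theory of locally linearly dependent operators (cf.\ \cite{BS}, \cite{Ba}).

\begin{lemma}
\label{lem.pack}
Suppose that $k$ is infinite. Let $U$ and $V$ be finite dimensional subspaces
of $A$, and let $s\ge0$ be an integer such that $s\dim V\le\dim U$. Then there
are $x_1,\dots,x_s\in U$ such that
$$
\dim(x_1V+\cdots+x_sV)=s\dim V.
$$
\end{lemma}

\begin{proof}
We argue by induction on $s$, the case $s=0$ being trivial. Suppose that
$W=x_1V+\cdots+x_{s-1}V$ has dimension $(s-1)\dim V$. For $x\in U$ define
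$$
\phi_x:V\to UV/W,\qquad \phi_x(v)=xv+W.
$$
Choose $x$ so that the rank $\rho$ of $\phi_x$ is as large as possible. If
$\rho=\dim V$, we take $x_s=x$.

Suppose that $\rho<\dim V$. Choose a non-zero $v\in\ker\phi_x$, and
$v_1,\dots,v_\rho\in V$ whose images form a basis of $\phi_x(V)$. We claim that
$\phi_y(v)\in\phi_x(V)$ for all $y\in U$. If this fails for some $y$, then the
$\rho+1$ vectors
$$
\phi_x(v_1)+\mu\phi_y(v_1),\ \dots,\ \phi_x(v_\rho)+\mu\phi_y(v_\rho),\ \phi_y(v)
$$
are linearly independent for $\mu=0$, and hence for all but finitely many
$\mu\in k$. For $\mu\ne0$ they all lie in the image of $\phi_{x+\mu y}$,
because $\phi_{x+\mu y}(v)=\mu\phi_y(v)$. This contradicts the choice of $x$.

The claim says that $Uv\subset W+xV$. Since $A$ is a domain,
$$
\dim U=\dim Uv\le(s-1)\dim V+\rho<s\dim V,
$$
contrary to the hypothesis on $s$.
\end{proof}

\begin{proposition}
\label{prop.zero}
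Suppose that $k$ is infinite and that $A_j\ne0$ for all $j\gg0$. Then
$e(E^2)=0$.
\end{proposition}

\begin{proof}
Choose $N\ge1$ such that $A_j\ne0$ for all $j\ge N$, and $\delta\ge1$ such that
$P_1$ and $P_2$ are generated in degrees $\le\delta$. Thus $A$ is generated as
an algebra in degrees $\le\delta$, and $\Tor_2^A(k,k)$ is concentrated in
degrees $\le\delta$. By Lemmas \ref{lem.series} and \ref{lem.depth},
$h(r)\sim\alpha r^{n-1}$ with $\alpha>0$ and $n\ge2$. In particular,
$h(r)\to\infty$, the ratio $h(r+j)/h(r)$ tends to $1$ for each fixed $j$, and
the limit
$$
\lambda=\lim_{r\to\infty}\frac r{h(r)}
$$
exists and is finite.

Fix $m\ge N$. For $r>N$ set
$$
s=\lfloor h(r)/h(m)\rfloor,\qquad w=r+m+N.
$$
By Lemma \ref{lem.pack}, applied to $U=A_r$ and $V=A_m$, there are
$x_1,\dots,x_s\in A_r$ such that the right ideal $I=x_1A+\cdots+x_sA$ satisfies
$$
\dim I_{r+m}=s\,h(m)>h(r)-h(m).
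$$
Right multiplication by a non-zero element of $A_{N+j}$ embeds $I_{r+m}$ in
$I_{w+j}$. Therefore
\begin{equation}
\label{eq.fill}
\dim I_{w+j}>h(r)-h(m)\qquad\text{for all } j\ge0.
\end{equation}
Define
$$
J=I+A_{\ge w},\qquad L=A/J.
$$

First we count generators of $J$. A word of degree $\ge w$ in the algebra
generators has an initial segment whose degree lies in $[w,w+\delta)$. So
$A_{\ge w}$ is generated as a right ideal by $A_w,\dots,A_{w+\delta-1}$. Hence
$J$ is generated by $x_1,\dots,x_s$ and $u$ further homogeneous elements with
degrees in $[w,w+\delta)$, where
$$
u=\sum_{j=0}^{\delta-1}\dim(A_{w+j}/I_{w+j})
\le\sum_{j=0}^{\delta-1}\bigl(h(w+j)-h(r)+h(m)\bigr)
$$
by \eqref{eq.fill}. As $m$ is fixed, it follows that
\begin{equation}
\label{eq.few}
u/h(r)\to0\qquad\text{as } r\to\infty.
\end{equation}

Next we bound the degrees of the relations. Let $F\to J$ be the surjection from
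a free module of rank $s+u$ given by these generators, and let $K$ be its
kernel. There is an exact sequence
$$
\Tor_2^A(L,k)\cong\Tor_1^A(J,k)\to K\otimes_Ak\to F\otimes_Ak .
$$
The composition factors of $L$ lie in degrees $<w$, so $\Tor_2^A(L,k)$ is
concentrated in degrees $<w+\delta$. The same is true of $F\otimes_Ak$. Thus
$K$ is generated in degrees $\le w+\delta$, and Lemma \ref{lem.upper} gives
\begin{align*}
e(D^2L)&\le(s+u-1)(w+\delta)-sr-uw\\
&=s(m+N+\delta)+u\delta-(w+\delta)\\
&\le\frac{h(r)}{h(m)}(m+N+\delta)+u\delta-r.
\end{align*}

On the other hand, $J\subset A_{\ge r}$, so $\dim L_{r-1}=h(r-1)$. By
Proposition \ref{prop.lower},
$$
e(E^2)\,h(r-1)\ \le\ \frac{h(r)}{h(m)}(m+N+\delta)+u\delta-r.
$$
Dividing by $h(r)$, letting $r\to\infty$, and using \eqref{eq.few}, we get
$$
e(E^2)\ \le\ \frac{m+N+\delta}{h(m)}-\lambda .
$$
This holds for every $m\ge N$, and the right-hand side tends to zero as
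$m\to\infty$.
\end{proof}

\begin{theorem}
\label{thm.domain}
Let $A$ be a finitely generated connected graded domain over a field. If $A$
has subexponential growth and global dimension three, then it is
Artin--Schelter regular.
\end{theorem}

\begin{proof}
Let $z$ be a central indeterminate of degree zero. The $k(z)$-algebra
$A\otimes_kk(z)$ is a localization of $A[z]$, so it is a domain. Its trivial
module has minimal resolution $P_\bullet\otimes_kk(z)$. Since the $P_i$ are
finitely generated, this extension of scalars changes neither the Hilbert
series of $A$ nor that of any $E^i$. We may therefore assume that $k$ is
infinite.

The set of $j$ such that $A_j\ne0$ is closed under addition. Dividing all
degrees by its greatest common divisor affects neither the hypotheses nor the
conclusion, so we may also assume that $A_j\ne0$ for $j\gg0$.

Now $A$ has polynomial growth by Lemma \ref{lem.series}. We have $E^0=E^1=0$ by
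Lemma \ref{lem.depth}, and $E^2=0$ by Propositions \ref{prop.pd} and
\ref{prop.zero}. Equation \eqref{eq.euler} with $L=k$ then shows that
$H_{E^3}(t)=\pm t^{-\ell}$. The sign must be positive, so $\dim E^3=1$.
\end{proof}

\section{Applications to noetherian algebras}
\label{sect.noeth}

We no longer assume that $A$ is a domain. Until the end of the proof of
Proposition \ref{prop.domain}, $A$ is a right noetherian connected graded
algebra of global dimension three. It has subexponential growth (section
\ref{sect.growth}), so Lemmas \ref{lem.pd1} and \ref{lem.series}(1) apply.

A finitely generated right module $M$ has a finite resolution by finitely
generated free modules. Its class in the Grothendieck group is recorded by the
Laurent polynomial
$$
q_M(t)=H_M(t)/H_A(t)\in\ZZ[t,t^{-1}].
$$
We define $\codim M$ to be the order of vanishing of $q_M$ at $t=1$, with
$\codim0=\infty$. If $M\ne0$, then $q_M(t)>0$ for $0<t<1$. So $q_M(1)$ is a
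non-negative integer, and
$$
\codim M=\min\{\codim M',\ \codim M/M'\}
$$
for every submodule $M'$. Finite dimensional modules have positive codimension
by Lemma \ref{lem.series}(1).

For $j=1,2$ let $N_j$ be the largest right ideal with $\codim N_j\ge j$. It
contains the image of every homogeneous map to $A$ from a module of codimension
$\ge j$. In particular, $aN_j\subset N_j$ for all homogeneous $a\in A$, so
$N_j$ is a two-sided ideal.

\begin{lemma}
\label{lem.N2}
$N_2=0$.
\end{lemma}

\begin{proof}
We have $N_2^*=\Hom_A(N_2,N_2)$. Evaluation on a finite set of generators
embeds this graded vector space in a finite direct sum of shifts of $N_2$.
Since $\codim N_2\ge2$, we have $e(N_2)=0$, and therefore $e(N_2^*)=0$.

Dualizing a finite presentation of $N_2$ exhibits $N_2^*$ as the kernel of a
map between finitely generated free left modules. The global dimension is
three, so $\pd N_2^*\le1$. By Lemma \ref{lem.pd1}, $N_2^*=0$. In particular,
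the inclusion $N_2\to A$ is zero.
\end{proof}

The first step in the next proof is the usual Euler characteristic argument
(cf.\ \cite{W} and \cite[Section 3]{ATV2}).

\begin{proposition}
\label{prop.domain}
A right noetherian connected graded algebra of global dimension three is a
domain.
\end{proposition}

\begin{proof}
Write $N=N_1$ and $B=A/N$. Then $q_B(1)=1$, and every non-zero right ideal of
$B$ has codimension zero. Let $b\in B$ be non-zero and homogeneous, and let $I$
be its right annihilator in $B$. Since $q_I(1)+q_{bB}(1)=1$ and
$q_{bB}(1)\ge1$, we have $q_I(1)=0$, whence $I=0$. Thus $B$ is a domain. It is
infinite dimensional because $\codim B=0$. It remains to show that $N=0$.

Computing with the minimal resolution of the left module $k$, we see that
$\Tor_3^A(B,k)$ is a submodule of a free left $B$-module. Computing with a
resolution of the right module $B$, we see that it is finite dimensional. So it
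is zero, and the right module $B$ has projective dimension at most two. Hence
there is an exact sequence of right modules
\begin{equation}
\label{eq.resN}
0\to F_1\to F_0\to N\to0
\end{equation}
in which $F_0$ and $F_1$ are finitely generated and free.

Applying $-\otimes_AB$ gives an exact sequence of finitely generated right
modules
$$
0\to T\to F_1\otimes_AB\to F_0\otimes_AB\to N/N^2\to0,
$$
where $T=\Tor_1^A(N,B)$. Thus $q_T=q_{N/N^2}-q_Nq_B$, which vanishes at $t=1$.
A free $B$-module has no non-zero submodule of positive codimension, so $T=0$.
It follows that multiplication is an isomorphism $N\otimes_AN\to N^2$.

We also have $\Tor_1^A(N,N)\cong\Tor_2^A(N,B)=0$. Applying $-\otimes_AN$ to
\eqref{eq.resN} therefore gives an exact sequence
$$
0\to F_1\otimes_AN\to F_0\otimes_AN\to N^2\to0,
$$
and so $q_{N^2}=q_N^2$. This shows that $\codim N^2\ge2$. By Lemma
\ref{lem.N2}, $N^2=0$. Then $q_N^2=0$, so $N=0$.
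\end{proof}

\begin{theorem}
\label{thm.main}
Let $A$ be a finitely generated connected graded algebra of global dimension
three over a field. The following conditions are equivalent:
\begin{enumerate}
\item $A$ is right noetherian;
\item $A$ is left noetherian;
\item $A$ is a domain of subexponential growth;
\item $A$ is Artin--Schelter regular.
\end{enumerate}
\end{theorem}

\begin{proof}
Condition (1) implies (3) by the theorem of Stephenson and Zhang quoted in
section \ref{sect.growth} and Proposition \ref{prop.domain}. Applying this to
the opposite algebra shows that (2) implies (3). By Theorem \ref{thm.domain},
(3) implies (4). Finally, (4) implies (1) and (2) by the results quoted in
section \ref{sect.regular}.
\end{proof}

\begin{corollary}
A finitely generated connected graded domain $A$ of global dimension three
either has exponential growth, or is noetherian with
$$
H_A(t)=\frac1{(1-t^a)(1-t^b)(1-t^c)}
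$$
for some positive integers $a$, $b$, $c$. In the second case $A$ has
GK-dimension three.
\end{corollary}

\begin{proof}
If the growth is subexponential, $A$ is Artin--Schelter regular by Theorem
\ref{thm.domain}, and section \ref{sect.regular} applies.
\end{proof}

\begin{corollary}
A right noetherian connected graded algebra of global dimension three that is
generated in degree one has either three generators and three quadratic
relations, or two generators and two cubic relations.
\end{corollary}

\begin{proof}
The algebra is regular by Theorem \ref{thm.main}, and regular algebras of
dimension three generated in degree one have such presentations
\cite[Theorem 1.5]{AS}.
\end{proof}

\begin{remark}
Neither half of condition (3) in Theorem \ref{thm.main} can be omitted. The
algebra $\bigl(k\langle x,y\rangle/(yx)\bigr)\otimes_kk[z]$ has global
dimension three and Hilbert series $(1-t)^{-3}$, but it is not a domain and so
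is not regular. The algebra $k\langle x,y\rangle\otimes_kk[z,w]$ is a domain of
global dimension three, but the last term in the minimal resolution of its
trivial module has rank two, so it fails the Gorenstein condition.

The dimension cannot be raised either. Let $R$ be one of the noetherian
non-Gorenstein domains of global dimension four constructed in \cite{RS}. For
$d\ge4$, the polynomial extension $S=R[z_1,\dots,z_{d-4}]$ is a noetherian
domain of global dimension $d$. Up to a shift of the grading,
$\Ext_S^{i+d-4}(k,S)\cong\Ext^i_R(k,R)$ as graded vector spaces, so $S$ also
fails the Gorenstein condition. Three is thus the largest global dimension in
which every noetherian connected graded algebra is Artin--Schelter regular.
\end{remark}

\end{document}
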